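\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\newcommand{\Nn}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bw}{\mathbf w}
\newcommand{\e}{\epsilon}
\newcommand{\hh}{\widehat h}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{Div}

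\title{Globally valued fields: the model companion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Ben Yaacov and Hrushovski \cite[Theorem 2.1]{BH} proved that $k(t)^{alg}$, with its usual heights, is existentially closed among globally valued fields (GVFs). Szachniewicz \cite{Sz} proved the same for $\Qq^{alg}$. The purpose of this paper is to find all existentially closed GVFs. We show that \emph{a GVF is existentially closed if and only if it is algebraically closed, has an element of positive height, and satisfies the absolute Siegel lemma}. Thus, once linear equations have solutions of the expected height, every consistent system of polynomial equations and strict height inequalities has a solution. Any characteristic is allowed, and so are archimedean places.

The three conditions are axiomatizable, so \emph{the theory of globally valued fields has a model companion}. This is Conjecture 1.4 of Ben Yaacov, Destic, Hrushovski and Szachniewicz \cite{BDHS}. It follows that $k(t)^{alg}$ and $\Qq^{alg}$ have model complete, decidable theories, and that their ultrapowers are existentially closed too. The two theorems of \cite{BH} and \cite{Sz} are special cases, and are not used in the proof.

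Those two theorems are the closest earlier results known to us. See \cite{CL} for a survey, and \cite{QY} for a refinement of \cite{Sz} to integral points on curves. The possibility that a condition on small sections characterizes existential closure is raised in the introduction of \cite{BDHS}. Related conditions appear as the Minkowski property in \cite{CM1}.

Our outline comes from \cite{BH}: maximize volume relative to the given type, and approximate the maximizer in the manner of Fujita. The proofs in \cite{BH} and \cite{Sz} finish with a Bertini theorem on a model over $k$ or $\Zz$, and an abstract GVF has no such model. We work instead with \emph{pencils}, the divisors $\log^+|f|$. Volume is convex in the direction of a pencil, and this replaces its differentiability. An ample divisor is close to an average of pencils, and this replaces Bertini. Volumes, Hilbert--Samuel formulas, Fujita approximation and differentiability have been developed over adelic curves in \cite{CM1,CM2,Liu,Se}. We prove the versions we need directly, and name their antecedents as we go.

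The axioms are given in \S\ref{s-gvf}. In \S\ref{s-classical} we check them for the classical fields, state the main theorem and draw its consequences.

Divisors and pencils are the subject of \S\ref{s-div}, and \S\ref{s-lin} contains the linear algebra.

Volume is introduced in \S\ref{s-vol}, and Fujita approximation is proved in \S\ref{s-fujita}. They lead to an intersection product in \S\ref{s-int}.

In \S\ref{s-types} we find a dense set of quantifier-free types, each determined by a transcendence basis of height zero. The main theorem is proved in \S\ref{s-ec}.

\medskip
\noindent{\bf Notation for sets and spans.}
For finite subsets $A,B$ of a field, $AB$ is the set of products $ab$, and $A^n$ is the set of products of $n$ elements of $A$. The linear span of $A$ over the base field $K$ is $\spn A$. We write $x^+=\max(x,0)$ and $\log|0|=-\infty$.

\section{Globally valued fields and Siegel's lemma}\label{s-gvf}

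\subsection{Heights}
We follow \cite{BDHS}. Let $e\ge0$. A model of $\mathrm{GVF}_e$ is a field $F$ with real-valued functions $h$ on the projective spaces over $F$. Viewed as functions of nonzero vectors, they are invariant under permutations and satisfy
\begin{gather*}
h(1,1)=0,\qquad h(x\otimes y)=h(x)+h(y),\\
h(x)\le h(x,y),\qquad h(x+y)\le h(x,y)+e .
\end{gather*}
A GVF is a model of some $\mathrm{GVF}_e$. The case $e=0$ is that of \cite{BH}; the predicates $R_t$ used there are rational combinations of heights. For $x\in F$ put $\hgt(x)=h(1,x)$.

Let $M_F$ be the set of all absolute values on $F$. If $F$ is countable, there is a measure space mapping to $M_F$ such that
\begin{equation}\label{integral}
h(x)=\int\max_i\log|x_i|_v\,dv
\end{equation}
\cite[Corollary 1.3]{BDHS}. In particular $\int\log|a|_v\,dv=0$ for $a\neq0$.

For an integer $n\ge1$ let $\omega_n$ be the function $\log^+|n|$ on $M_F$. By Ostrowski's theorem $\omega_n=\omega_2\log_2n$, so $\hgt(n)=\hgt(2)\log_2n$. Moreover
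\[
\log|x_1+\dots+x_n|\le\max_i\log|x_i|+\omega_n .
\]
A root of $X^n+a_1X^{n-1}+\dots+a_n$ has height at most $h(1,a_1,\dots,a_n)+\hgt(2)$.

\subsection{Existential closure}
The logic is real-valued, and quantifiers range over sets of bounded height. An ultraproduct consists of the classes of sequences of bounded height.

A GVF $K$ is \emph{existentially closed} if every finite system of polynomial equations, inequations and strict inequalities on heights, with parameters in $K$, which has a solution in a GVF extension of $K$, has one in $K$. Equivalently, every extension of $K$ embeds over $K$ in an ultrapower of $K$. If the existentially closed models of $\mathrm{GVF}_e$ form an elementary class, their theory is the model companion. See \cite[\S12]{BDHS} for these generalities.

For a subspace $W\subset K^m$, let $h(W)$ be the height of its vector of Pl\"ucker coordinates.

\begin{defn}
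A GVF $K$ is a \emph{Siegel field} if:
\begin{enumerate}
\item[(S1)] $K$ is algebraically closed.
\item[(S2)] Some element of $K$ has positive height.
\item[(S3)] For all $m\ge r\ge1$ and $\e>0$, each $r$-dimensional subspace $W\subset K^m$ has a basis $b_1,\dots,b_r$ with
\[
h(b_1)+\dots+h(b_r)<h(W)+r\hgt(r)+\e .
\]
\end{enumerate}
\end{defn}

The term $r\hgt(r)$ vanishes when $e=0$. We borrow the name from \cite{GR2}, where it is used for algebraic extensions of $\Qq$ and an arbitrary error term depending on $r$ is allowed.

\begin{lem}\label{elementary}
The Siegel fields form a $\forall\exists$-axiomatizable class of models of $\mathrm{GVF}_e$; in particular this class is closed under ultraproducts. Every countable subset of a Siegel field lies in a countable Siegel subfield.
\end{lem}

\begin{proof}
We must bound the heights of the witnesses in terms of $e$ and the heights of the parameters. For (S1) use the bound on roots above. Given (S1), taking powers and roots turns (S2) into the existence of $x$ with $1\le\hgt(x)\le2$. In (S3), present $W$ by a matrix of rank $r$; then $h(W)$ is bounded in terms of the heights of the entries. Scale each $b_j$ so that one coordinate is $1$. All its coordinates then have height at most $h(W)+r\hgt(r)+\e$.

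For the last statement, adjoin witnesses and algebraic closures countably many times.
\end{proof}

\section{Classical structures}\label{s-classical}

For $\alpha>0$ we have the following GVFs.

(a) $k(t)^{alg}[\alpha]$, where the height is trivial on the field $k$ and $\hgt(t)=\alpha$.

(b) $\Qq^{alg}[\alpha]$, where the Weil height is scaled so that $\hgt(2)=\alpha$.

In each case these conditions determine the GVF structure; see \cite[\S12]{BH} for (a) and \cite{BDHS} for both. The next proposition is the absolute Siegel lemma, which goes back to Roy--Thunder \cite{RT} and Zhang \cite{Zh}. We derive it in our normalization.

\begin{prop}\label{classical}
The structures (a) and (b) are Siegel fields.
\end{prop}

\begin{proof}
Only (S3) needs proof, and it is unaffected by scaling the height.

(a) We may take $k=k^{alg}$ and $\alpha=1$. Choose $b_1,\dots,b_r$ successively, with $W_j=\spn{b_1,\dots,b_j}$, so that $b_j\in W\setminus W_{j-1}$ and
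\[
h(b_j)<\lambda_j+\e,\qquad \lambda_j=\inf\{h(x):x\in W\setminus W_{j-1}\}.
\]
The $\lambda_j$ are nondecreasing. Choose nondecreasing rationals $\mu_j\in(\lambda_j-\e,\lambda_j]$. Let $C\to\Pp^1$ be a smooth projective curve, of degree $D$, such that the $b_j$ are defined over $k(C)$ and $D\mu_j\in\Zz$. Then $W$ defines a subbundle $\cW\subset\Oo_C^m$ of degree $-Dh(W)$.

Take a point $p\in C$ with uniformizer $\pi$, and a basis $e_1,\dots,e_r$ of the stalk $\cW_p$ adapted to the flag $(W_j)$. Let $\cW'$ agree with $\cW$ away from $p$ and have basis $\pi^{-D\mu_j}e_j$ at $p$. Its degree is $D(\sum\mu_j-h(W))$.

Suppose $x\in W_j\setminus W_{j-1}$ is defined over a cover $C'$ of $C$. The line subbundle through $x$ in the pullback of $\cW'$ has degree at most
\[
(\mu_j-h(x))\deg(C'/\Pp^1)\le0 .
\]
So $\Oo(1)$ is nef on the bundle of lines in $\cW'$. By Kleiman's theorem \cite{Kl} its top self-intersection, which is $-\deg\cW'$, is nonnegative. Hence $\sum h(b_j)<h(W)+2r\e$.

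(b) Use the Weil height. Zhang's theorem on successive minima (\cite{Zh}; see \cite[Th\'eor\`eme 3.1]{GR1}) gives the following. A hermitian vector bundle of rank $r$ over a ring of integers has, over $\Qq^{alg}$, a basis whose heights sum to at most the height of its determinant plus $\frac r2\sum_{j=2}^r\frac1j+\e$. Note that $\sum_{j=2}^r\frac1j\le\log r$.

Choose a number field over which $W$ is defined. At finite places give $W$ the sup norm. At an infinite place choose a set $I$ of $r$ indices whose Pl\"ucker coordinate is largest, and put $\|x\|^2=\sum_{i\in I}|x_i|^2$. The determinant then has height $h(W)$. By Cramer's rule $\max_i|x_i|\le\sqrt r\,\|x\|$ on $W$. So returning to sup norms costs at most another $\frac r2\log r$.
\end{proof}

\begin{lem}\label{prime}
Let $K$ be an algebraically closed GVF with prime field $k_0$, and let $t\in K$ have positive height. Then $K$ contains $\Qq^{alg}[\hgt(2)]$ if $\hgt(2)>0$, and contains $k_0(t)^{alg}[\hgt(t)]$ otherwise.
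\end{lem}

\begin{proof}
By the uniqueness recalled above, it suffices to see that the height is trivial on $k_0^{alg}$ when $\hgt(2)=0$. In that case almost all absolute values in \eqref{integral} are ultrametric. A nonzero element integral over $\Zz$ has absolute value at most $1$ at all of these, hence exactly $1$ almost everywhere by the product formula.
\end{proof}

\begin{thm}\label{main}
A globally valued field is existentially closed if and only if it is a Siegel field. For every $e\ge0$, the theory $\mathrm{GVF}_e$ has a model companion, obtained by adding the axioms {\rm(S1)--(S3)}.
\end{thm}

The proof is completed in \S\ref{s-ec}. Part (3) of the next corollary extends to all sentences the comparison of universal theories in \cite[\S2]{BH}.

\begin{cor}\label{complete}\leavevmode
\begin{enumerate}
\item Every embedding between Siegel fields is elementary. Every ultraproduct of fields $k_i(t)^{alg}[1]$, and every ultrapower of $\Qq^{alg}$, is existentially closed.
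\item Two Siegel fields are elementarily equivalent if and only if they have the same characteristic and the same value of $\hgt(2)$.
\item For every sentence $\varphi$,
\[
\lim_{p\to\infty}\varphi^{\Ff_p(t)^{alg}[1]}=\varphi^{\Cc(t)^{alg}[1]}=\lim_{\alpha\to0}\varphi^{\Qq^{alg}[\alpha]} .
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from Theorem \ref{main}, Lemma \ref{elementary} and Proposition \ref{classical}. In (2) the condition is clearly necessary. For sufficiency, pass to ultrapowers, so that both fields have an element of height exactly $1$. By Lemma \ref{prime} they contain copies of the same Siegel field, and these are elementary substructures. For (3), apply (2) to ultraproducts.
\end{proof}

\begin{cor}\label{decidable}
Let $K$ be $k(t)^{alg}[1]$, or $\Qq^{alg}$ with the Weil height. There is an algorithm which computes $\varphi^K$ to any prescribed accuracy, for any sentence $\varphi$ with rational piecewise linear connectives and cut-off functions.
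\end{cor}

\begin{proof}
Consider classical two-sorted structures consisting of a field, an ordered field $R$, and $R$-valued heights. Impose the axioms of $\mathrm{GVF}_1$, the bounded forms of (S1)--(S3) from Lemma \ref{elementary}, the characteristic of $K$, and all strict rational bounds on $\hgt(2)$ that hold in $K$. For each real-valued formula add an $R$-valued function symbol, with axioms expressing its inductive definition. This is a recursively enumerable theory, and $(K,\Rr)$ is a model.

In any model, the elements of finite height, with the standard parts of the heights, form a Siegel field. By Corollary \ref{complete}(2) it is elementarily equivalent to $K$. Since quantifiers range over bounded heights, induction shows that the value of a formula in this field is the standard part of the corresponding symbol. By G\"odel's completeness theorem, a statement $q<\varphi<q'$ with $q,q'\in\Qq$ is therefore provable exactly when it is true in $K$. Now enumerate proofs.
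\end{proof}

\section{Divisors and pencils}\label{s-div}

From here through \S\ref{s-types}, $K\subset F$ is an extension of countable GVFs, and $K$ is algebraically closed. The letter $k$ now denotes an integer.

\subsection{Divisors}
For a finite nonempty set $A\subset F^\times$ let $\phi_A=\max_{a\in A}\log|a|$, a function on $M_F$. Thus $\phi_{AB}=\phi_A+\phi_B$. Let $\Div(F)$ be the set of functions $(\phi_A-\phi_B)/n$. It is a $\Qq$-vector space, closed under $\max$ and $\min$, and ordered pointwise. Every divisor is bounded above by some $\phi_A$ with $1\in A$.

By \eqref{integral}, the GVF structure gives an order-preserving linear map $\ell:\Div(F)\to\Rr$ with $\ell(\phi_A)=h(A)$. The corresponding map on $\Div(K)$ is denoted $\deg$. We also view $c\in\Div(K)$ as a function on $M_F$, and then $\ell(c)=\deg c$. Since $K$ is algebraically closed, each such $c$ has the form $\phi_U-\phi_{U'}$ with $U,U'\subset K^\times$.

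Write $L\preceq L'$ if
\[
L+q\log|s|+c\le L'
\]
for some $q\in\Qq$, $s\in F^\times$, and $c\in\Div(K)$ with $\deg c\ge0$. This preorder is compatible with sums and positive rational multiples, and $\ell$ preserves it.

The \emph{pencil} of $f\in F$ is the divisor $P_f=\log^+|f|$, so $\ell(P_f)=\hgt(f)$. Since $P_0=P_1=0$, we may always assume $f\neq0$.

\begin{lem}[Averaging]\label{average}
Let $A=\{a_0,\dots,a_k\}\subset F^\times$ with $a_0=1$, and let $M>k$. There is $c_0\ge0$ in $\Div(K)$ such that for every $n\ge1$ there are $g_1,\dots,g_M\in F$ with
\[
P_{g_i}\le n\phi_A+c_0,\qquad\sum_{i=1}^MP_{g_i}\ge(M-k)(n\phi_A-c_0).
\]
\end{lem}

\begin{proof}
Choose distinct $z_1,\dots,z_M\in K^\times$ and put $g_i=\sum_jz_i^ja_j^n$. Any $k+1$ rows of the matrix $(z_i^j)$ form an invertible matrix. Let $c_0=\omega_{k+1}+\max_xP_x$, where $x$ ranges over the $z_i^j$ and the entries of all these inverses. As $\phi_A\ge0$, the first inequality follows.

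For every set $I$ of $k+1$ indices we also have $n\phi_A\le\max_{i\in I}\log|g_i|+c_0$. So at each absolute value at least $M-k$ of the $P_{g_i}$ are at least $n\phi_A-c_0$. The others are nonnegative.
\end{proof}

The next lemma converts an inequality of divisors into equations. It is a form of the positivity criterion \cite[Theorem 1.8]{BDHS}, and the seminorm in the proof comes from the proof of that criterion (see also \cite{CL}).

\begin{lem}\label{integrality}
Suppose $\phi_S\le\phi_A$, and let $\e>0$. There are $k_1\in\Nn$ and a finite set $C\subset F^\times$ such that, for all $k\ge k_1$, each element of $S^k$ is a signed sum of at most $2^{k\e}$ elements of $A^{k-k_1}C$, repetitions allowed.
\end{lem}

\begin{proof}
Put $\rho=2^{-\e}$ and fix $s\in S$. Let $R\subset F$ be the subring generated by $A/s$. Give it the submultiplicative seminorm
\[
\|x\|=\inf\Big\{\sum|n_\alpha|\rho^{|\alpha|}:\ x=\sum n_\alpha(a/s)^\alpha,\ n_\alpha\in\Zz\Big\},
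\]
where $\alpha$ ranges over multi-indices on $A$. We claim that $\|1\|<1$.

Otherwise the completion of $R$ is a nonzero Banach ring. Such a ring has a bounded multiplicative seminorm \cite[Theorem 1.2.1]{Be}, and this seminorm satisfies $|a/s|\le\rho<1$ for all $a\in A$.

If it is ultrametric, it is at most $1$ on $R$. So the elements $a/s$ generate a proper ideal of the Noetherian domain $R$. Some discrete valuation of the fraction field is then positive on all of them, and it extends to a real valuation of $F$.

If it is not ultrametric, it is a power of $|\sigma(\cdot)|$ for a homomorphism $\sigma:R\to\Cc$. A nonzero element of $R$ is not a zero divisor in $R\otimes\Cc$, so it vanishes on a nowhere dense subset of $\mathrm{Hom}(R,\Cc)$. By Baire's theorem we can perturb $\sigma$ to be injective, keeping $|\sigma(a/s)|<1$. It then extends to the countable field $F$.

In both cases we get an absolute value on $F$ with $|a|<|s|$ for all $a\in A$. This contradicts the hypothesis and proves the claim.

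So $1=\sum n_\alpha(a/s)^\alpha$ with $\sum|n_\alpha|\rho^{|\alpha|}<1$, which forces $n_0=0$. For a large $D$, the same for all $s\in S$, we get
\[
s^D=\sum_{1\le|\alpha|\le D}n_\alpha a^\alpha s^{D-|\alpha|}.
\]
Apply these relations to a monomial of degree $k$ in $S$ until every exponent of an element of $S$ is below $D$. The result is $\sum n_{\alpha\beta}a^\alpha s^\beta$, where $\beta$ is a multi-index on $S$, with $|\alpha|+|\beta|=k$, $|\beta|<D|S|$ and $\sum|n_{\alpha\beta}|\rho^{|\alpha|}\le1$. Hence $\sum|n_{\alpha\beta}|\le\rho^{-k}$. Take $k_1=D|S|$ and $C=(A\cup S)^{k_1}$.
\end{proof}

\section{Weighted families}\label{s-lin}

A \emph{weighted family} in a $K$-vector space is a finite list $\ba=(a_i,c_i)_i$ of vectors $a_i$ with weights $c_i\in\Div(K)$. A finite set of vectors is regarded as a family with zero weights. The \emph{rank} $r$ of $\ba$ is the dimension of its span $W$. Fix a determinant on $W$, write $c_I=\sum_{i\in I}c_i$, and put
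\[
\delta(\ba)=\max_I\big(\log|\det a_I|+c_I\big),\qquad\chi(\ba)=\deg\delta(\ba).
\]
Here $I$ ranges over the index sets for which $a_I$ is a basis of $W$. By the product formula, $\chi$ does not depend on the determinant. In rank zero, $\chi=0$.

Injective linear maps and repetition of members preserve $\chi$. Adding $c$ to all weights adds $r\deg c$ to $\chi$. For finite $U\subset K^\times$, a member $(a,c+\phi_U)$ can be traded for the members $(ua,c)$, $u\in U$, without changing $\delta$.

A pair $(b,c)$ is \emph{$\nu$-dominated} by $\ba$ if $b$ is a sum of at most $\nu$ terms $xa_i$, each with $x\in K^\times$ and $\log|x|+c\le c_i$.

\begin{lem}\label{chi}\leavevmode
\begin{enumerate}
\item If $a_I$ is a basis of $W$, then $\chi(\ba)\ge\deg c_I$.
\item Adjoining a member $(a,c)$ with $\deg c\ge0$ does not decrease $\chi$.
\item Let $A$ be a finite set of rank $r$. If every member of $\bb$ is $\nu$-dominated by $A$, then $\chi(\bb)\le\chi(A)+r\hgt(\nu)$.
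\end{enumerate}
\end{lem}

\begin{proof}
(1) is the product formula. In (2), if $a\in W$ the maximum is taken over more terms, and otherwise $\chi$ changes by $\deg c$. For (3), we may adjoin $A$ to $\bb$, by (2). Each determinant of $\bb$ then expands into at most $\nu^r$ terms, giving $\delta(\bb)\le\delta(A)+r\omega_\nu$.
\end{proof}

\begin{lem}\label{exact}
Let $\ba,\ba'$ be weighted families in the same space, with spans $W,W'$, and let $r=\dim W+\dim W'$.
\begin{enumerate}
\item If a common subfamily $\bb$ of $\ba$ and $\ba'$ spans $W\cap W'$, then
\[
\chi(\bb)+\chi(\ba\cup\ba')\le\chi(\ba)+\chi(\ba')+r\hgt(2).
\]
\item There is a family $\bb$, each member of which is $(r+1)$-dominated both by $\ba$ and by $\ba'$, such that
\[
\chi(\bb)+\chi(\ba\cup\ba')\ge\chi(\ba)+\chi(\ba')-r\hgt(2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bw=(w_i,c_i)_i$ be the family in $W\oplus W'$ made of $\ba$ in the first summand and $\ba'$ in the second. Then $\chi(\bw)=\chi(\ba)+\chi(\ba')$. The sum map $\pi:W\oplus W'\to W+W'$ takes $\bw$ to $\ba\cup\ba'$. Identify its kernel $Z$ with $W\cap W'$ by $b\mapsto(b,-b)$, and choose compatible determinants on the three spaces.

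(1) The product $\det(b_I)\det(\pi w_J)$ is, up to sign, the determinant of the vectors $(b_i,0)-(0,b_i)$ and $w_j$, for $i\in I$ and $j\in J$. This is a signed sum of at most $2^r$ determinants of $\bw$, each with the same total weight as the product. So $\delta(\bb)+\delta(\pi\bw)\le\delta(\bw)+r\omega_2$.

(2) For each $J$ such that $\pi w_J$ is a basis, and each $i$, write $\pi w_i=\sum_{j\in J}x_{ij}\pi w_j$. Let $\bb$ consist of all the vectors
\[
z_{J,i}=w_i-\sum_{j\in J}x_{ij}w_j\in Z,
\]
with weights
\[
c_{J,i}=\min\Big(c_i,\ \min_{x_{ij}\ne0}(c_j-\log|x_{ij}|)\Big).
\]
These vectors span $Z$. Projecting to the two summands gives the required domination.

Fix $v\in M_K$ and choose $J$ attaining $\delta(\pi\bw)$ at $v$. By Cramer's rule $\log|x_{ij}|+c_i\le c_j$ at $v$, so $c_{J,i}=c_i$ there. In the decomposition $Z\oplus\spn{w_J}\cong Z\oplus(W+W')$, the vector $w_i$ is $(z_{J,i},\pi w_i)$. Laplace expansion writes each $\det w_I$ as a signed sum of at most $2^r$ products $\det(z_{J,I'})\det(\pi w_{I\setminus I'})$. Hence $\delta(\bw)\le\delta(\bb)+\delta(\pi\bw)+r\omega_2$ at $v$.
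\end{proof}

\subsection{Consequences of Siegel's lemma}
From now on $K$ is a Siegel field. Let $\dim W=r\ge1$, and let $\xi=(\xi_i,c_i)_i$ be a weighted family spanning the dual space $W^*$. For $b\ne0$ in $W$ put
\[
n_\xi(b)=\max_i(\log|\xi_i(b)|+c_i)\in\Div(K).
\]
Then $W$ has a basis with
\begin{equation}\label{weighted}
\sum_{j=1}^r\deg n_\xi(b_j)\le\chi(\xi)+r\hgt(r)+1 .
\end{equation}
For zero weights this is (S3) for the image of $W$ under $(\xi_i)_i$. In general, adding one divisor to all weights changes both sides equally, so we may assume $c_i=\phi_{U_i}$. Trading $(\xi_i,\phi_{U_i})$ for the members $(u\xi_i,0)$, $u\in U_i$, then changes neither side.

For a weighted family $\ba$ in $F$ and $L\in\Div(F)$, write $\ba\le L$ if $\log|a_i|+c_i\le L$ for all $i$.

\begin{lem}\label{basis}
Let $\ba\le L$ have rank $r\ge1$. There are linearly independent $b_1,\dots,b_r\in F$ and weights $c'_j$ such that $(b_j,c'_j)\le L$ and
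\[
\sum_j\deg c'_j\ge\chi(\ba)-3r\hgt(r)-1 .
\]
\end{lem}

\begin{proof}
On the span $W$ of $\ba$, consider the forms $\xi_J=\det(\,\cdot\,,a_J)$, $|J|=r-1$, with weights $c_J-\delta(\ba)$. They span $W^*$. Fix an absolute value on $K$, and choose $I$ attaining $\delta(\ba)$ there.

For all $i$ and $J$ we have $\log|\xi_J(a_i)|+c_J-\delta(\ba)\le-c_i$. Evaluating $r$ of the forms on the basis $a_I$ and expanding the determinant gives
\[
\delta(\xi)+\log|\det a_I|\le-c_I+\omega_{r!}.
\]
Thus $\delta(\xi)\le-\delta(\ba)+r\omega_r$ everywhere, and $\chi(\xi)\le-\chi(\ba)+r\hgt(r)$.

Next write $b=\sum_{i\in I}x_ia_i$. Then $x_i=\pm\xi_{I\setminus\{i\}}(b)/\det a_I$, so $\log|x_i|\le n_\xi(b)+c_i$ at the chosen absolute value. It follows that $\log|b|\le n_\xi(b)+L+\omega_r$ on all of $M_F$. Take the basis given by \eqref{weighted}, and put $c'_j=-n_\xi(b_j)-\omega_r$.
\end{proof}

We also need an approximate form of Dirichlet's unit theorem. It follows from (S3) in rank two.

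\begin{lem}\label{dirichlet}
Let $c\in\Div(K)$ with $\deg c\ge0$, and let $\e>0$. There is $a\in K^\times$ with $\deg(\log|a|-c)^+<\e$.
\end{lem}

\begin{proof}
As $c=\phi_U-\phi_{U'}$, there are $g_1,\dots,g_m\in K^\times$ such that at each absolute value $c$ equals one of the $\log|g_i|$. Put $\Delta=2\hgt(2)+1$. By (S2) there is $\theta\ge0$ in $\Div(K)$ with $\deg\theta>m\Delta$.

Let $n\ge1$ and $c_i=n(c-\log|g_i|)$. Since $\sum_i(\theta-|c_i|)^+\ge\theta$, some $c'=c_i$ satisfies $\deg(\theta-|c'|)^+>\Delta$. Let $\xi$ consist of the forms $x$, $y$, $x+y$ on $K^2$, with respective weights $0$, $c'$, $\theta+\min(0,c')$. Separating the cases $c'\ge0$ and $c'\le0$, we find
\[
\delta(\xi)=c'+\theta,\qquad n_\xi(1,0)+n_\xi(0,1)=c'+\theta+(\theta-|c'|)^+ .
\]
So the coordinate basis violates \eqref{weighted}. A basis satisfying \eqref{weighted} therefore contains a multiple of some $(z,1)$ with $z\ne0$. Its other member $b$ has $\deg n_\xi(b)\ge\min(0,\deg c')=0$. Hence
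\[
\deg\max(\log|z|,c')\le\deg c'+\deg\theta+\Delta .
\]
For $a=g_iz^{1/n}$ this says $\deg(\log|a|-c)^+\le(\deg\theta+\Delta)/n$. Take $n$ large.
\end{proof}

\section{Volume via small sections}\label{s-vol}

Through \S\ref{s-types}, $K$ is a countable Siegel field and $F$ is finitely generated over $K$, of transcendence degree $d\ge1$. We scale the heights so that some $\tau\in K$ has height $1$. Then $c\preceq tP_\tau$ whenever $c\in\Div(K)$ and $t\ge\deg c$ is rational. By a \emph{type} we mean a GVF structure on the field $F$ extending that of $K$, viewed as a functional on $\Div(F)$. The given structure $\ell$ is one such.

Let $H^0(L)$ be the span of all $s\in F$ such that $(s,c)\le L$ for some $c\in\Div(K)$.

\begin{lem}\label{dimension}
Let $L\le\phi_A$ with $1\in A$. Let $X$ be a normal projective model of the algebraic closure of $K(A)$ in $F$. There is a Cartier divisor $D$ on $X$ with $H^0(nL)\subset H^0(X,nD)$ for all $n\ge1$. In particular $\dim H^0(nL)=O(n^{\dim X})$.
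\end{lem}

\begin{proof}
If $(s,c)\le nL$, then $\log|s|\le n\phi_A$ at every absolute value trivial on $K$. Real valuations of subfields extend to $F$. So $s$ is algebraic over $K(A)$, since otherwise $|s|>1$ for an absolute value trivial on $K(A)$. Now apply the inequality to the prime divisors of $X$, and take for $D$ an effective Cartier divisor bounding the poles of the elements of $A$.
\end{proof}

The following is a finitary version of the volume defined by positive degrees in \cite{Ch,CM1}. We omit the usual factorial.

\begin{defn}
For $L\in\Div(F)$, put $\hh(L)=\sup\{\chi(\ba):\ba\le L\}\ge0$, and
\[
\vol(L)=\inf_{m\ge1}\ \limsup_{n\to\infty,\ m\mid n}\ \frac{\hh(nL)}{n^{d+1}} .
\]
\end{defn}

\begin{lem}\label{volume}\leavevmode
\begin{enumerate}
\item $\vol(tL)=t^{d+1}\vol(L)$ for $t\in\Qq_{>0}$.
\item If $L\preceq L'$, then $\vol(L)\le\vol(L')$.
\item $\vol(L)$ is finite. If it is positive, then $\ell'(L)>0$ for every type $\ell'$.
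\item If $1\in A$ and $K(A)$ has transcendence degree less than $d$ over $K$, then $\vol(\phi_A)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from the definition, since the upper limit can only decrease when $m$ is replaced by a multiple.

For (2), let $L+q\log|s|+c\le L'$ and $nq\in\Zz$. The map $(a_i,c_i)\mapsto(s^{nq}a_i,c_i+nc)$ takes families below $nL$ to families below $nL'$, and does not decrease $\chi$.

If $b\ne0$ and $(b,c)\le nL$, then $\deg c\le n\ell'(L)$ by the product formula for $\ell'$. So Lemma \ref{basis} gives
\[
\hh(nL)\le rn\,\ell'(L)^++3r\hgt(r)+1,\qquad r=\dim H^0(nL).
\]
Together with Lemma \ref{dimension}, this proves (3) and (4).
\end{proof}

The next statement is an arithmetic form of the classical base-point-free pencil trick.

\begin{prop}[Convexity along pencils]\label{convex}
For all $L\in\Div(F)$ and $f\in F^\times$, the function $t\mapsto\vol(L+tP_f)$ is convex on $\Qq$. In particular it is continuous.
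\end{prop}

\begin{proof}
Let $\ba\le L_1$ and $\ba'\le L_2$, and take $\bb$ and $r$ as in Lemma \ref{exact}(2). Then $\ba\cup\ba'\le\max(L_1,L_2)$. After subtracting $\omega_{r+1}$ from its weights, $\bb$ lies below $\min(L_1,L_2)$. Hence
\[
\hh(L_1)+\hh(L_2)\le\hh(\max(L_1,L_2))+\hh(\min(L_1,L_2))+R\hgt(2R+2),
\]
where $R=\dim H^0(L_1)+\dim H^0(L_2)$.

Take $L_1=nL$ and $L_2=nL+nt\log|f|$, with $t>0$ and $nt\in\Zz$. Their maximum is $n(L+tP_f)$, and their minimum is $n(L-tP_f)+nt\log|f|$. Adding $\log|f^{nt}|$ to a divisor changes neither $\hh$ nor $\dim H^0$. The error term is $O(n^d\log n)$, so
\[
2\vol(L)\le\vol(L+tP_f)+\vol(L-tP_f).
\]
This holds for every $L$ and every rational $t>0$, which gives convexity on $\Qq$.
\end{proof}

\section{Fujita approximation}\label{s-fujita}

Fix $f_1,\dots,f_N\in F^\times$ generating $F$ over $K$, with $f_1=\tau$, and put $E=\sum_iP_{f_i}$. We call a finite set $A\subset F^\times$ \emph{ample} if it contains $A_0=\{1,f_1,\dots,f_N\}$. An \emph{ample divisor} is one of the form $\phi_A/q$, with $A$ ample and $q$ a positive integer. The divisor $E$ is ample. Ampleness is preserved by positive rational multiples, and by adding nonnegative rational multiples of pencils.

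For an ample set $A$, put
\[
\chi_\infty(A)=\liminf_n\chi(A^n)/n^{d+1}.
\]
(Over number fields, $n\mapsto\chi(A^n)$ is an arithmetic Hilbert function as in \cite{PS}.) By Lemma \ref{chi}(2), $\chi(A^n)$ is nondecreasing in $n$. So the lower limit can be computed along any arithmetic progression, and $\chi_\infty(A^p)=p^{d+1}\chi_\infty(A)$. Also $\chi_\infty(A)\le\vol(\phi_A)$, because $A^n\le n\phi_A$.

We use the following geometric result \cite[Theorems 2.13 and 3.5]{LM}. Let $R_n\subset H^0(Y,nD)$ be a graded linear series on a projective variety $Y$ of dimension $d+1$, such that $R_n$ defines a birational map onto its image for all $n\ge1$. Then $\rho=\lim\dim R_n/n^{d+1}$ exists, and for each $\eta>0$ there is $p$ with
\begin{equation}\label{LM}
\lim_{k\to\infty}\frac{\dim R_p^k}{(pk)^{d+1}}\ge\rho-\eta .
\end{equation}
Here $R_p^k$ is the span of the $k$-fold products. The ground field in \cite{LM} is algebraically closed and uncountable, of any characteristic; extending $K$ to such a field changes none of the dimensions.

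Arithmetic Fujita approximation is due to Chen \cite{Ch} and Yuan \cite{Y2}, and over adelic curves to Liu \cite{Liu}. The filtration by minima used below is that of \cite{Ch,BC}.

\begin{prop}\label{fujita}
Let $\vol(L)>0$ and $\eta\in\Qq_{>0}$. There are an ample set $S$ and $q\ge1$ with
\[
\phi_S/q\preceq L+\eta E,\qquad\vol(\phi_S/q)\ge\chi_\infty(S)/q^{d+1}\ge\vol(L)-\eta .
\]
\end{prop}

\begin{proof}
By Lemmas \ref{basis} and \ref{dimension}, for some $m$ there is a pair $(s,c)\le mL$ with $s\ne0$ and $\deg c\ge0$. Taking powers, we may assume $m\ge3/\eta$. Replacing $L$ by $L-\frac1m\log|s|$, we may assume $s=1$. Put $L_1=mL+E$.

Let $W_{n,j}$ be the span of all $b$ such that $(b,c')\le nL_1$ for some $c'$ of degree at least $j$. With a new variable $T$, put $R_0=K$ and
\[
R_n=\bigoplus_{j\ge0}W_{n,j}T^j\subset F[T]\qquad(n\ge1).
\]
Then $R_nR_{n'}\subset R_{n+n'}$. We have $W_{n,j}=0$ for $j>n\ell(L_1)$. So by Lemma \ref{dimension} this is a graded linear series on $X\times\Pp^1$, where $X$ is a projective model of $F$. The pairs $(1,c)$, $(f_i,c)$ and $(1,c+P_\tau)$ lie below $L_1$. Hence every $R_n$ with $n\ge1$ contains $1$, the $f_i$ and $T$, and defines a birational map.

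A linearly independent family $(b_i,c'_i)\le nL_1$ gives independent elements $b_iT^j\in R_n$, for $0\le j\le\deg c'_i$. By Lemma \ref{basis},
\[
\dim R_n\ge\hh(nL_1)-O(n^d\log n).
\]
Thus $\rho\ge\vol(L_1)\ge m^{d+1}\vol(L)$. Choose $p$ as in \eqref{LM}.

Span $R_p$ by finitely many nonzero elements $s_iT^{j_i}$, where $(s_i,c_i)\le pL_1$ and $\deg c_i\ge j_i$. Lemma \ref{dirichlet} gives $a_i\in K^\times$ and $\gamma\in\Div(K)$ with $\deg\gamma\le1$ such that
\[
\log|a_i|\le c_i-j_iP_\tau+\gamma\quad\text{for all }i .
\]
Let $S_0$ consist of the elements $a_is_i$ and $\tau^{j_i}a_is_i$. Then $\phi_{S_0}\le pL_1+\gamma$.

Consider all products $bT^j$ of $k$ of the elements $a_is_iT^{j_i}$. They span $R_p^k$. For each of them, both $b$ and $\tau^jb$ lie in $S_0^k$. By Lemma \ref{chi}(2), $\chi(S_0^k)$ is at least the value of $\chi$ on the family of pairs $(b,jP_\tau)$.

Let $V_j$ be the span of those $b$ which occur with an exponent at least $j$. From these pairs choose a basis of $V_0$, starting with the largest exponents. Lemma \ref{chi}(1) gives
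\[
\chi(S_0^k)\ge\sum_{j\ge1}\dim V_j\ge\dim R_p^k-\dim V_0=\dim R_p^k-O(k^d).
\]

To obtain $S$, divide $S_0$ by one of its elements and adjoin $f_1,\dots,f_N$. Then $\chi_\infty(S)\ge p^{d+1}(\rho-\eta)$ and $\phi_S\preceq pL_1+2E$. Take $q=pm$.
\end{proof}

\begin{lem}\label{monotone}
If $S$ and $A$ are ample and $\phi_S\preceq\phi_A$, then $\chi_\infty(S)\le\chi_\infty(A)$.
\end{lem}

\begin{proof}
Replace $S$ and $A$ by a common power. We may then assume $\phi_{S'}+c\le\phi_A$, where $S'=sS$ for some $s\in F^\times$, and $c=\phi_U-\phi_{U'}\in\Div(K)$ has nonnegative degree. Thus $\phi_{S'U}\le\phi_{AU'}$. Given $\e>0$, take $k_1$ and $C$ from Lemma \ref{integrality} for this inequality. Since $1\in A$ and $K(A)=F$, there are $g\in F^\times$ and $k_0$ with $gC\subset\spn{A^{k_0}}$.

Expand the elements of $gC$ in terms of $A^{k_0}$. We obtain $\nu\in\Nn$ and $c_0\in\Div(K)$, independent of $k\ge k_1$, such that all the pairs
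\[
(gbu^k,\ -k\phi_{U'}-c_0),\qquad b\in(S')^k,\ u\in U,
\]
are $\nu\lfloor2^{k\e}\rfloor$-dominated by $A^{k+k_0}$. On the family of these pairs, $\chi$ takes the value
\[
\chi(S^k)+(k\deg c-\deg c_0)\dim\spn{S^k}.
\]
So Lemma \ref{chi}(3) gives, for fixed $\e$,
\[
\chi(S^k)\le\chi(A^{k+k_0})+k\e\hgt(2)\dim\spn{A^{k+k_0}}+O(k^d).
\]
Here $\dim\spn{A^n}=O(n^d)$, with a constant depending only on $A$. Divide by $k^{d+1}$, let $k\to\infty$, and then let $\e\to0$.
\end{proof}

\begin{cor}\label{HS}
If $A$ is ample, then $\vol(\phi_A)=\chi_\infty(A)$.
\end{cor}

\begin{proof}
We know that $0\le\chi_\infty(A)\le\vol(\phi_A)$, so assume $\vol(\phi_A)>0$. Apply Proposition \ref{fujita} to $\phi_A$. As $E\le N\phi_A$, we get $\phi_S/q\preceq(1+N\eta)\phi_A$. After clearing denominators, Lemma \ref{monotone} gives
\[
\vol(\phi_A)-\eta\le(1+N\eta)^{d+1}\chi_\infty(A).
\]
Let $\eta\to0$.
\end{proof}

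\section{The intersection product of pencils}\label{s-int}

Corollary \ref{HS} gives two descriptions of the volume of an ample divisor. The first is convex along pencils. We now show that the second is concave.

\begin{lem}\label{affine}
If $H$ is ample and $f\in F^\times$, then $t\mapsto\vol(H+tP_f)$ is affine on $\Qq_{\ge0}$.
\end{lem}

\begin{proof}
By Proposition \ref{convex}, it suffices to prove midpoint concavity at $t,t+t',t+2t'$ for $t,t'>0$. After scaling, we may assume that $t'$ is an integer and that $H+tP_f=\phi_A$, where $A=A_1\{1,f\}$ with $A_1$ ample. Put $g=f^{t'}$ and $B=\{1,g\}$, so that $t'P_f=\phi_B$.

The sets $A^nB^n$ and $g^nA^nB^n$ have union $A^nB^{2n}$, and both contain $g^nA^n$. We claim that for large $n$ the intersection of their spans is $g^n\spn{A^n}$.

Let $X$ be the projective variety with homogeneous coordinates $A$. It is covered by the affine charts with rings $R_a=K[A/a]$, $a\in A$. Each $R_a$ contains $f$ or $f^{-1}$. Suppose that $y$ and $g^ny$ both lie in $\spn{A^nB^n}$. If $f\in R_a$, this space is contained in $a^nR_a$. If $f^{-1}\in R_a$, it is contained in $g^na^nR_a$. In either case $y\in a^nR_a$. So $y\in H^0(X,\Oo(n))$, which equals $\spn{A^n}$ for large $n$ by Serre's theorem. This proves the claim.

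Lemma \ref{exact}(1) now gives
\[
\chi(A^n)+\chi(A^nB^{2n})\le2\chi(A^nB^n)+O(n^d).
\]
Hence $\chi_\infty(A)+\chi_\infty(AB^2)\le2\chi_\infty(AB)$, and Corollary \ref{HS} finishes the proof.
\end{proof}

Let $\cP\subset\Div(F)$ be the cone of nonnegative rational combinations of pencils. For $u=(u_1,\dots,u_d)\in F^d$ we abbreviate the formal product $P_{u_1}\cdots P_{u_d}$ by $\Pi_u$, and the sum $\sum_jP_{u_j}$ by $\Sigma_u$. Part (3) below is a form of Siu's inequality, whose arithmetic version is due to Yuan \cite{Y1}.

\begin{thm}\label{product}
There is a symmetric, nonnegative, multilinear product $(H_0\cdots H_d)$ on $\cP$ with $(H^{d+1})=\vol(H)$. It has the following properties.
\begin{enumerate}
\item It vanishes if two of the factors are the same pencil.
\item It is monotone for $\preceq$ in each factor.
\item For $H\in\cP$, $f\in F$ and every $t\in\Qq$,
\[
\vol(H+tP_f)\ge(H^{d+1})+(d+1)\,t\,(H^dP_f).
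\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $g_1,\dots,g_M$ be any list in $F^\times$ that includes $f_1,\dots,f_N$, and let $Q(t)=\vol(\sum t_iP_{g_i})$. On $\Qq_{>0}^M$ these divisors are ample, so $Q$ is affine in each variable by Lemma \ref{affine}. It is therefore given there by a polynomial of degree at most one in each variable. By Proposition \ref{convex} we can let the variables tend to zero one at a time, so the same polynomial gives $Q$ on $\Qq_{\ge0}^M$. By homogeneity,
\[
Q(t)=\sum_{|I|=d+1}\vol\Big(\sum_{i\in I}P_{g_i}\Big)\prod_{i\in I}t_i .
\]
Define the product by polarizing $Q$. It does not depend on the list, since $(d+1)!\,(H_0\cdots H_d)$ is the coefficient of $t_0\cdots t_d$ in $\vol(\sum t_iH_i)$. Nonnegativity and (1) follow from the formula for $Q$.

By (1), for $H\in\cP$ and rational $T\to\infty$ we have
\begin{equation}\label{leading}
\vol(H+T\Sigma_u)=(d+1)!\,(\Pi_uH)\,T^d+O(T^{d-1}).
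\end{equation}
Since $\vol$ is monotone, so is $H\mapsto(\Pi_uH)$. Multilinearity gives (2).

In (3), equality holds for $t\ge0$, by (1). A convex function which agrees with an affine function on a half-line lies above it everywhere. So (3) follows from Proposition \ref{convex}.
\end{proof}

\section{Quantifier-free types with a basis of height zero}\label{s-types}

The first proposition is an equidistribution statement. Its proof follows the variational method of \cite{SUZ,Y1}.

\begin{prop}\label{rigid}
Let $u\in F^d$ satisfy $(\Pi_uP_\tau)>0$. Then $u$ is a transcendence basis of $F$ over $K$. Every type $\ell'$ giving all the $u_j$ height zero satisfies
\[
\ell'(P_g)=\frac{(\Pi_uP_g)}{(\Pi_uP_\tau)}\qquad\text{for all }g\in F.
\]
\end{prop}

\begin{proof}
We have $\vol(P_\tau+\Sigma_u)=(d+1)!\,(\Pi_uP_\tau)>0$. So the first statement follows from Lemma \ref{volume}(4).

Let $g,g'\in F$ and $a,b\in\Qq_{\ge0}$ satisfy $a(\Pi_uP_g)>b(\Pi_uP_{g'})$. Theorem \ref{product}(3), with $H=aP_g+T\Sigma_u$, gives
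\[
\vol(H-bP_{g'})\ge(d+1)!\,\big(a(\Pi_uP_g)-b(\Pi_uP_{g'})\big)T^d-O(T^{d-1}).
\]
This is positive for large $T$. Since $\ell'(\Sigma_u)=0$, Lemma \ref{volume}(3) gives $a\ell'(P_g)>b\ell'(P_{g'})$. Apply this to the pairs $(g,\tau)$ and $(\tau,g)$, and use $\ell'(P_\tau)=1$.
\end{proof}

Next we approximate the given type $\ell$ by a $d$-th power of an ample divisor. This is the maximization argument of \cite[\S5]{BH}. A penalty term takes the place of finite dimensionality.

\begin{lem}\label{legendre}
For every $\e>0$ there are an ample $H\in\cP$ and a real $\kappa>0$ such that
\[
|\kappa^{-1}(H^dP_{f_i})-\ell(P_{f_i})|<2\e\qquad(1\le i\le N).
\]
\end{lem}

\begin{proof}
For $L\in\Div(F)$ put
\[
\|L\|=\inf\{t\in\Qq_{>0}:L\preceq tE\},\qquad\sigma(L)=\ell(L)+\e\|L\| .
\]
These are finite. Indeed, if $L\le\phi_A$, choose $g\in F^\times$ and $k$ with $gA\subset\spn{A_0^k}$; then $\phi_A+\log|g|\le kE+c$ for some $c\in\Div(K)$, and $c\preceq tP_\tau\le tE$ for large $t$. The function $\sigma$ is subadditive, homogeneous for positive rationals, and monotone for $\preceq$.

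The set $A_0^n$, with all weights equal to $nP_\tau$, lies below $2nE$. By Lemma \ref{chi}(1), $\hh(2nE)\ge n\dim\spn{A_0^n}\ge n\binom{n+d}d$. So $\vol(E)>0$. Whenever $\vol(L)>0$ we have $\ell(L)>0$ and $\vol(L)\le\|L\|^{d+1}\vol(E)$. Hence
\[
\kappa=\sup_{\vol(L)>0}\frac{\vol(L)}{\sigma(L)^{d+1}}
\]
is positive, and at most $\e^{-d-1}\vol(E)$.

We claim that the supremum can be taken over ample elements of $\cP$. First, for any ample $G$ and rational $\eta\in(0,1)$ there are $g_1,\dots,g_M\in F$ and $\beta\in\Qq_{>0}$ with
\begin{equation}\label{avg}
\beta P_{g_j}\preceq G\quad(1\le j\le M),\qquad(1-\eta)G\preceq G':=\frac\beta M\sum_jP_{g_j}.
\end{equation}
To see this, write $G=\phi_A/q$ and apply Lemma \ref{average}. For an integer $n_0\ge\deg c_0$ we have $c_0\preceq n_0\phi_A$. So we can take $\beta=1/(q(n+n_0))$, choosing first $M$ and then $n$ large.

Now let $\vol(L)>\eta$. Take $G=\phi_S/q$ from Proposition \ref{fujita}, and $G'$ from \eqref{avg}. Then $H=G'+\eta E$ is an ample element of $\cP$, with
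\[
H\preceq L+2\eta E,\qquad\vol(H)\ge(1-\eta)^{d+1}(\vol(L)-\eta).
\]
Letting $\eta\to0$ proves the claim.

After scaling, we get ample $H_n\in\cP$ with $\sigma(H_n)\to1$ and $\vol(H_n)\to\kappa$. For $t\in\Qq$ we have $\|tP_{f_i}\|\le|t|$. So Theorem \ref{product}(3) and the definition of $\kappa$ give
\begin{align*}
\vol(H_n)+(d+1)\,t\,(H_n^dP_{f_i})&\le\vol(H_n+tP_{f_i})\\
&\le\kappa\big((\sigma(H_n)+t\ell(P_{f_i})+\e|t|)^+\big)^{d+1}.
\end{align*}
Taking $t=1$ shows that the nonnegative numbers $(H_n^dP_{f_i})$ are bounded. Pass to a subsequence along which they converge, say to $\kappa y_i$. Then for all small rational $t$, of either sign,
\[
1+(d+1)ty_i\le(1+t\ell(P_{f_i})+\e|t|)^{d+1}.
\]
Hence $|y_i-\ell(P_{f_i})|\le\e$. Take $H=H_n$ with $n$ large.
\end{proof}

\begin{prop}\label{dense}
Let $L_1,\dots,L_m\in\Div(F)$ and $\e_0>0$. There is a transcendence basis $u$ of $F$ over $K$ such that every type $\ell'$ giving all the $u_j$ height zero satisfies $|\ell'(L_i)-\ell(L_i)|<\e_0$ for all $i$.
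\end{prop}

\begin{proof}
By linearity and the product formula, it suffices to treat finitely many divisors $\phi_A$ with $1\in A$. In the notation of Lemma \ref{average}, every type $\ell'$, including $\ell$, satisfies
\[
\frac{\sum_j\ell'(P_{g_j})}{nM}-\frac{\deg c_0}n\le\ell'(\phi_A)\le\frac{\sum_j\ell'(P_{g_j})}{n(M-k)}+\frac{\deg c_0}n .
\]
Choose $M$ large in terms of $k$, $\ell(\phi_A)$ and $\e_0$, and then $n$ large. Then $\ell'(\phi_A)$ is close to $\ell(\phi_A)$ as soon as each $\ell'(P_{g_j})$ is close to $\ell(P_{g_j})$. So it suffices to treat finitely many pencils. Enlarging the list $f_1,\dots,f_N$, we may assume that these are the $P_{f_i}$.

Let $0<\e<1/3$, and take $H$ and $\kappa$ from Lemma \ref{legendre}. Choose $\eta$ with $d\eta(H^dE)<\kappa\e$, and apply \eqref{avg} to $G=H$. By Theorem \ref{product}(2),
\[
((G')^dE)\ge(1-\eta)^d(H^dE).
\]
The left side is the average of $\beta^d(\Pi_uE)$ over the $M^d$ tuples $u=(g_{j_1},\dots,g_{j_d})$. Choose $u$ for which this quantity is at least the average. Since $\beta P_{u_j}\preceq H$ for all $j$, each of the numbers
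\[
(H^dP_{f_i})-\beta^d(\Pi_uP_{f_i})\qquad(1\le i\le N)
\]
is nonnegative. Their sum is at most $d\eta(H^dE)<\kappa\e$. Therefore the numbers $x_i=\kappa^{-1}\beta^d(\Pi_uP_{f_i})$ satisfy $|x_i-\ell(P_{f_i})|<3\e$.

As $f_1=\tau$, we have $|x_1-1|<3\e$, and so $(\Pi_uP_\tau)>0$. By Proposition \ref{rigid}, $u$ is a transcendence basis and $\ell'(P_{f_i})=x_i/x_1$. This differs from $\ell(P_{f_i})$ by at most $3\e(1+\ell(P_{f_i}))/(1-3\e)$. Take $\e$ small.
\end{proof}

\section{Existential closedness of Siegel fields}\label{s-ec}

The solutions can be found among the preimages of torsion points under one rational map to a torus. A sequence of points of a variety is \emph{generic} if it eventually leaves every proper closed subset.

\begin{thm}\label{points}
Let $K$ be a countable Siegel field, and $X$ an irreducible variety over $K$ of dimension $d\ge1$. Give $F=K(X)$ any GVF structure extending that of $K$. Let $A_1,\dots,A_m\subset F^\times$ be finite nonempty sets, and let $\e>0$. There is a dominant rational map $u:X\dashrightarrow\mathbb G_m^d$ with the following property. For every generic sequence $x_n\in X(K)$ such that $\hgt(u_j(x_n))\to0$ for all $j$, and for all large $n$,
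\[
|h(A_i(x_n))-h(A_i)|<\e\qquad(1\le i\le m).
\]
Such sequences exist, with all the $u_j(x_n)$ roots of unity.
\end{thm}

\begin{proof}
Take $u$ from Proposition \ref{dense}, for the divisors $\phi_{A_i}$ and accuracy $\e$. Fix a nonprincipal ultrafilter on $\Nn$. The map $f\mapsto(f(x_n))_n$ embeds $F$ over $K$ in the ultrapower of the pure field $K$. The classes of bounded height form a relatively algebraically closed subfield, which contains $K$ and the images of the $u_j$. So the image of $F$ lies in the GVF ultrapower.

Pulling back the heights gives a type $\ell'$ in which the $u_j$ have height zero. Thus the ultralimit $\ell'(\phi_{A_i})$ of $h(A_i(x_n))$ differs from $h(A_i)$ by less than $\e$. As the ultrafilter was arbitrary, the inequality holds for all large $n$.

An algebraically closed field has infinitely many roots of unity. So the torsion points are Zariski dense in $\mathbb G_m^d$, and their preimages are dense in $X$. Since $X$ has only countably many closed subsets, these preimages contain a generic sequence.
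\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be a Siegel field. Consider a finite system over $K$, with a solution $a$ in some GVF extension. By Lemma \ref{elementary} we may replace $K$ by a countable Siegel subfield containing the parameters. If $a$ is algebraic over $K$, it lies in $K$. Otherwise let $X$ be its locus over $K$, so that $K(X)=K(a)$.

The system involves the heights of finitely many vectors of polynomials in $a$. Let the $A_i$ be their sets of nonzero coordinates, and apply Theorem \ref{points} with $\e$ small. The points $x_n$ satisfy the equations because they lie on $X$. For large $n$ they satisfy the inequations by genericity, and the height inequalities by the theorem. So $K$ is existentially closed.

Next we show that every GVF $K$ embeds in a Siegel field. If all heights on $K$ vanish, use $K(t)^{alg}[1]$. Otherwise extend the structure to $K^{alg}$. For Galois extensions this is \cite[Proposition 1.10]{BDHS}, and for purely inseparable ones put $h(x)=p^{-n}h(x^{p^n})$. By Lemma \ref{prime} and Proposition \ref{classical}, $K^{alg}$ contains a Siegel field $K_0$. We have just proved that $K_0$ is existentially closed, so $K^{alg}$ embeds in an ultrapower of $K_0$. This ultrapower is a Siegel field by Lemma \ref{elementary}.

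Now let $K$ be existentially closed. Each instance of (S1)--(S3) with parameters in $K$ asks for a solution of a finite system. That system is solvable in a Siegel field containing $K$, hence in $K$. So $K$ is a Siegel field.

Finally, a GVF is a model of $\mathrm{GVF}_e$ exactly when $\hgt(2)\le e$, a condition preserved by extensions. So the existentially closed models of $\mathrm{GVF}_e$ are the Siegel fields among its models. They form an elementary class by Lemma \ref{elementary}, and their theory is the model companion.
\end{proof}

\begin{question}
The algorithm of Corollary \ref{decidable} is a search through proofs. Is there a primitive recursive one?
\end{question}

\begin{thebibliography}{BDHS}

\bibitem[BH]{BH} I. Ben Yaacov, E. Hrushovski, \emph{Globally valued function fields: existential closure}, arXiv:2212.07269.

\bibitem[BDHS]{BDHS} I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz, \emph{Globally valued fields: foundations}, arXiv:2409.04570.

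\bibitem[Be]{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[BC]{BC} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[CL]{CL} A. Chambert-Loir, \emph{La logique continue des corps globalement valu\'es}, S\'eminaire Bourbaki, exp. 1240, arXiv:2506.20120.

\bibitem[Ch]{Ch} H. Chen, \emph{Arithmetic Fujita approximation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[CM1]{CM1} H. Chen, A. Moriwaki, \emph{Arakelov geometry over adelic curves}, Lecture Notes in Math. 2258, Springer, 2020.

\bibitem[CM2]{CM2} H. Chen, A. Moriwaki, \emph{Hilbert--Samuel formula and positivity over adelic curves}, arXiv:2207.02033.

\bibitem[GR1]{GR1} \'E. Gaudron, G. R\'emond, \emph{Minima, pentes et alg\`ebre tensorielle}, Israel J. Math. 195 (2013); arXiv:1109.2812.

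\bibitem[GR2]{GR2} \'E. Gaudron, G. R\'emond, \emph{Corps de Siegel}, J. reine angew. Math. 726 (2017).

\bibitem[Kl]{Kl} S. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. 84 (1966).

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Liu]{Liu} C. Liu, \emph{Arithmetic Fujita approximation over adelic curves}, Manuscripta Math. 177 (2026); arXiv:2401.15271.

\bibitem[PS]{PS} P. Philippon, M. Sombra, \emph{Hauteur normalis\'ee des vari\'et\'es toriques projectives}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[QY]{QY} B. Qu, C. Yang, \emph{Limit distribution of algebraic integral points on curves}, arXiv:2609.39505.

\bibitem[RT]{RT} D. Roy, J. L. Thunder, \emph{An absolute Siegel's lemma}, J. reine angew. Math. 476 (1996).

\bibitem[Se]{Se} A. S\'edillot, \emph{Differentiability of the $\chi$-volume function over an adelic curve}, arXiv:2303.03377.

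\bibitem[Sz]{Sz} M. Szachniewicz, \emph{Existential closedness of $\overline{\Qq}$ as a globally valued field via Arakelov geometry}, arXiv:2306.06275.

\bibitem[SUZ]{SUZ} L. Szpiro, E. Ullmo, S. Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. 127 (1997).

\bibitem[Y1]{Y1} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Y2]{Y2} X. Yuan, \emph{On volumes of arithmetic line bundles}, Compos. Math. 145 (2009).

\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
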